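\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\MS}{M\mathit{String}}
\newcommand{\BS}{B\mathit{String}}
\newcommand{\MUs}{MU\langle 6\rangle}
\newcommand{\BUs}{BU\langle 6\rangle}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
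\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{String manifolds and topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that string manifolds provide enough cycles for topological modular forms: every class in $\TMF_*(X)$ is represented by a closed string manifold over $X$ after multiplication by a power of the periodicity class. This is the surjective half of a Conner--Floyd theorem, and we show that the injective half is false. The proof rests on a splitting theorem for $K(n)$-local $E_\infty$-rings. It implies that $\TMF$ is $K(2)$-locally a wedge summand of string bordism at the primes $2$ and $3$.
\end{abstract}
\maketitle

\section{Introduction}

Sullivan \cite{Sul67} and Baas \cite{Baa73} obtained new homology theories by allowing manifolds to have singularities of prescribed cone type. The Morava $K$-theories, the Johnson--Wilson theories and the first elliptic homology theories \cite{LRS95} arose in this way, so they came with geometric cycles from the start. Baas and Laures \cite{BL13} carried the construction over to Quinn spectra in order to keep the structured versions of such theories attached to manifolds. In good cases smooth cycles suffice. Conner and Floyd \cite{CF66} recovered complex $K$-theory from complex bordism by a change of coefficients, and Hopkins and Hovey \cite{HH92} did the same for real $K$-theory and spin bordism.

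Topological modular forms have remained outside this picture. The spectrum $\TMF$ is built by obstruction theory, and it is not Landweber exact at $2$ and $3$. McTague \cite{McT13} showed that its connective version is not the quotient of string bordism by a sequence of manifolds. What one has is the string orientation $\varphi:\MS\to\tmf$, which is onto on coefficients. This alone says little about other spaces. The map from oriented bordism to ordinary homology is also onto on coefficients, and yet there are cycles which no manifold represents.

The purpose of this paper is to show that there are no such cycles for $\TMF$. We prove that
\begin{equation}\label{CF}
\MS_*(X)\otimes_{\MS_*}\TMF_*\lra\TMF_*(X)
\end{equation}
is onto for every $X$, with no prime inverted and no completion (Theorem \ref{main}). Hence every class in $\TMF_*(X)$, once multiplied by a suitable power of $\Delta^{24}$, is the fundamental class of a closed string manifold mapping to $X$. We also prove that \eqref{CF} is not injective in general. So exactly one half of the theorem of Hopkins and Hovey survives for $\TMF$.

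The main step is a splitting theorem which holds at all heights (Theorem \ref{split}). It shows that at the primes $2$ and $3$ the map $L_{K(2)}\MS\to L_{K(2)}\TMF$ has a section, and that $\TMF$-characteristic numbers detect $K(2)$-local string bordism. These are height two analogues of results of Anderson, Brown and Peterson \cite{ABP67}, and they have been sought for some time. Hovey and Ravenel \cite{HR95} split $\MS$ at $3$ after smashing with a finite complex. At $2$, Laures and Schuster \cite{LS19} split it $K(2)$-locally after smashing with an auxiliary Thom spectrum, and Tokic \cite{Tok25} did so after a finite Galois extension. Devalapurkar \cite{Dev24} derived a connective $2$-primary splitting from several conjectures. Our section needs no auxiliary factor and no conjecture. We do not obtain the connective splitting, and we do not identify the complementary summand.

This work is organized as follows. In Section 2 we recall cubical structures, extract Weierstrass coordinates from them and prove a flatness property of $\BS$. Section 3 contains the splitting theorem. Its proof combines norms and transfers with a Mittag-Leffler argument. In Section 4 we apply it to string bordism at heights one and two. Section 5 constructs a finite Galois extension of localized string bordism and uses it to bound torsion. These bounds allow us to remove the completions in Section 6, where the statements about \eqref{CF} are proved.

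\section{Cubical structures and string bordism}

In this section we collect what is needed about the string orientation. Let $G$ be a formal group over a ring $B$ with coordinate $z$. A bar denotes pullback along the inversion $[-1]$ of $G$. Let $C^1$ be the group scheme of functions $f:G\to\G_m$ with $f(0)=1$. Let $C^3$ be the group scheme of symmetric functions $f:G^3\to\G_m$ which are $2$-cocycles in any two variables and satisfy $f(t_1,t_2,0)=1$. The second difference is a homomorphism $\delta^2:C^1\to C^3$. A \emph{cubical structure} on $G$ is a section
\[
s=dz\;\frac{z(t_1+t_2)\,z(t_1+t_3)\,z(t_2+t_3)}{z(t_1)\,z(t_2)\,z(t_3)\,z(t_1+t_2+t_3)}\;f(t_1,t_2,t_3),\qquad f\in C^3 .
\]
This notion does not depend on $z$, see \cite{AHS01}. We use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item \cite{AHS01} For an even periodic ring spectrum $E$, the rings $E_0BU$, $E_0\BUs$ and $E_0\MUs$ represent $C^1$, $C^3$ and the cubical structures on the formal group of $E$. An elliptic curve $C$ carries a unique cubical structure $\sigma$ which is defined on all of $C\times C\times C$.
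\item \cite{AHR10}, \cite[Ch.~10]{DFHH14} There is an $E_\infty$-map $\varphi:\MS\to\tmf$ whose restriction to $\MUs$ induces $\sigma$.
\item \cite[\S2]{HR95} For each prime $p$ there is a nontrivial finite $p$-local complex $D$ with even cells such that $\MUs\wedge D$ is a wedge of even suspensions of $BP$. For $p\ge5$ one can take $D=S^0$.
\item \cite{Hop02}, \cite{Dev19} The map $\varphi$ is onto on homotopy groups.
\end{enumerate}
\end{thm}

Part (4) enters only in the last section, after Theorem \ref{main}.

Put $z_i=z(t_i)$ and write a cubical structure as $s=dz\cdot z(t_2+t_3)(z_2z_3)^{-1}h$. Then $h\in B((z_1))[[z_2,z_3]]$ is symmetric in $z_2,z_3$ and equals $1$ for $z_2=0$. Hence
\[
h=1+x(z_1)\,z_2z_3+y(z_1)\,z_2z_3(z_2+z_3)+\cdots .
\]
The leading poles are the same as for the additive group with $f=1$, where $h=1+z_2z_3/z_1(z_1+z_2+z_3)$. So $x=z^{-2}+\cdots$ and $y=-z^{-3}+\cdots$. Let $V(s)\subset B((z))$ be the span of $1,x,y$, filtered by the order of the pole.

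\begin{lemma}\label{weier}
The filtered module $V(s)$ does not depend on $z$. Moreover:
\begin{enumerate}
\item An automorphism of $(G,s)$ which acts trivially on $V(s)$ is the identity.
\item For an elliptic curve $C$ we have $V(\sigma)=H^0(C,\mathcal O(3\cdot0))$. Over a field, $\Aut(\hat C,\sigma)=\Aut(C)$.
\item If $B$ is torsion free and $\bar s=s$, there are unique $a_i\in B$ with
\[
y^2+a_1xy+a_3y\equiv x^3+a_2x^2+a_4x+a_6\pmod{zB[[z]]}.
\]
They define a Weierstrass curve $C(s)$ which is functorial in $(G,s)$, and $C(\sigma)=C$.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of coordinate multiplies $h$ by a symmetric series $1+z_2z_3(\cdots)$ with coefficients in $B$ and makes a substitution in $z_2$ and $z_3$. Both operations act on $1,x,y$ by triangular matrices. An automorphism as in (1) fixes the coordinate $-x/y$.

In (2) take for $z$ a rational function. Then $h$ is rational, and its coefficients $x,y$ are regular away from the origin. An automorphism of $(\hat C,\sigma)$ preserves $V(\sigma)$ and hence the coordinate ring of $C\setminus0$. So it comes from $C$. The converse follows from the uniqueness of $\sigma$.

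In (3) there are unique $a_i$ for which the difference of the two sides has the form $cz^{-1}+O(z)$. The vanishing of $c$ is independent of all choices. Over $B\otimes\Q$ we may take the logarithm as coordinate. Then $x$ is even and $y$ is odd, so $c=0$. The congruence is therefore intrinsic, and a change of the basis $x,y$ changes the $a_i$ by the usual Weierstrass substitution.
\end{proof}

For $p\in\{2,3\}$ put $N=3$ if $p=2$ and $N=4$ if $p=3$. The spectrum $\TMF(N)_{(p)}$ is even periodic, its $\pi_0$ is a regular noetherian ring of dimension two, and it is faithfully flat over the stack of formal groups of height at most $2$. The next result is an integral form of the calculations of Kitchloo, Laures and Wilson in Morava $K$-theory \cite{KL02,KLW04}. We include a proof.

\begin{prop}\label{flat}
Let $p\in\{2,3\}$ and $E=\TMF(N)_{(p)}$. Then $E_*\BS$ is even and flat over $E_*$, and it is a quotient of $E_*\BUs$. The scheme $\Spec E_0\BS$ is contained in $\{f\in C^3\mid \bar f=f\}$, with equality for $p=3$.
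\end{prop}

\begin{proof}
At $3$ the space $\BS$ is the factor of $\BUs$ which is fixed by conjugation, and everything follows. Let $p=2$. Realification $r$ is invariant under conjugation, so the last assertion follows from the others.

Put $\Psi=\Omega^2B\mathit{Spin}=SO/U$ and $\Phi=\Omega^2\BS$. With $c$ denoting complexification, Bott periodicity gives fibrations of infinite loop spaces
\[
BSp\to BU\xrightarrow{r}\Psi,\qquad \Phi\to\Psi\to\CP,\qquad \Phi\xrightarrow{c}\BUs\xrightarrow{r}\BS .
\]
Since $BSp$ and $\Psi$ have even cells, $BU\to\Psi$ is onto in homology. The composite $\CP\to BU\to\Psi\to\CP$ is an equivalence. So $\Psi\simeq\Phi\times\CP$, and $\Phi$ has even torsion free homology.

Let $E_0\to k$ be a map to an algebraically closed field, let $G$ be the resulting formal group, and write $Y^\#=\Spec(E_0Y\otimes k)$. We claim that $C^3\to\Phi^\#$ is an epimorphism of affine group schemes. It is then flat. So the complex $E_0\BUs\otimes^L_{E_0\Phi}E_0$ has all its fibres concentrated in degree zero. As $E_0$ is regular of finite dimension, this complex is a flat module in degree zero. The bar spectral sequence of the third fibration then collapses and gives the proposition.

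It remains to prove the claim. The double loop of conjugation corresponds to minus conjugation under Bott periodicity. Hence $r$ embeds $\Psi^\#$ in $\{f\in C^1\mid f\bar f=1\}$, and $c$ induces the map $\theta:C^1\to\Psi^\#$, $g\mapsto g/\bar g$. Moreover $\Phi^\#=\Psi^\#/\Hom(G,\G_m)$. The composite of $\delta^2$ with $C^3\to\Phi^\#$ is induced by $\theta$. So we must show that $C^3$ maps onto the quotient $Q$ of $\Phi^\#$ by the image of $\theta$.

If $f\bar f=1$ and $f\equiv1$ modulo $z-\bar z$, then $f=\theta(g)$ for $g=(f\bar z-z)/(\bar z-z)$. The ideal $(z-\bar z)$ defines $G[2]$. Therefore $Q=\Psi'/\Hom(G[2],\G_m)$, where $\Psi'$ is the image of $\Psi^\#$ under restriction to $G[2]$. In characteristic zero this is trivial.

Suppose $k$ has characteristic $2$ and $G$ has height $n\in\{1,2\}$. Then $z-\bar z$ has order $2^n$. Write $f=\sum f_iz^i$ and expand $f\bar f$ in powers of $z\bar z$. For $i\ne j$ the series $z^i\bar z^j+z^j\bar z^i$ has even order at least $i+j-1+2^n$. So for $0<l<2^n$ the coefficient of $(z\bar z)^l$ is $f_l^2$ plus a combination of products $f_if_j$ with $i+j<2l$ and $i,j<2^n$. These coefficients vanish on $\Psi'$, which therefore has order at most $2^{2^n-1}$. Thus $Q$ is trivial for $n=1$ and has order at most $2$ for $n=2$.

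For $n=2$ we have $G=\hat C$ with $C$ supersingular. Let $t\in C^3(k)$ be the ratio of $\sigma$ and the cubical structure defined by $z$. Lift its image in $\Phi^\#(k)$ to $f\in\Psi^\#(k)$. Since $\bar\sigma=\sigma$, we have
\[
\delta^2f=t/\bar t=\delta^2(\bar z/z)^{\pm1}.
\]
There are no nontrivial homomorphisms $G\to\G_m$ over a reduced $k$-algebra, so $\delta^2$ is injective on $k$-points. Hence $f=(\bar z/z)^{\pm1}=1+az^3+\cdots$ with $a\neq0$. This is nontrivial on $G[2]$, whereas $\Hom(G[2],\G_m)$ has only one $k$-point. So $t$ is nontrivial in $Q(k)$, and the claim follows.
\end{proof}

\section{Splittings}

In this section we give a criterion for a homotopy fixed point spectrum of Morava $E$-theory to split off an $E_\infty$-ring. If a group acts on a commutative ring, the \emph{inertia group} of a prime $\p$ consists of the elements which preserve $\p$ and act trivially on the quotient by $\p$. If a finite group $P$ acts on an $E_\infty$-ring $Y$, there is a multiplicative norm $N_P:\pi_0Y\to\pi_0Y^{hP}$ which lifts $b\mapsto\prod_{g\in P}gb$. Using norms to produce classes in the image of a transfer is a familiar device from group cohomology, see \cite{Eve91}.

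\begin{lemma}\label{transfer}
Let a finite group $\Gamma$ act on a $p$-local $E_\infty$-ring $Y$. Let $\bar Y$ be the quotient of $\pi_0Y$ by an invariant ideal containing $p$, let $f\in\bar Y^\Gamma$, and let $\mathcal H$ be a set of subgroups of $\Gamma$. Suppose that for each prime $\p$ of $\bar Y$ with $f\notin\p$, a Sylow $p$-subgroup of the inertia group is conjugate into a member of $\mathcal H$. Let $J\subset\pi_0Y^{h\Gamma}$ be the sum of the images of the transfers from the groups in $\mathcal H$. Then some element of $J$ maps to a power of $f$ in $\bar Y$.
\end{lemma}

\begin{proof}
Let $f\notin\p$. Let $\Gamma_\p$ be the stabilizer of $\p$, let $I$ be its inertia group and let $P$ be a Sylow $p$-subgroup of $I$. The conjugates of $\p$ other than $\p$ intersect in an ideal which is not contained in $\p$. By the linear independence of characters, this ideal contains an element $b$ with $\sum_{g\in\Gamma_\p/I}gb\notin\p$. Lift $b$ to $\pi_0Y$. The element $\tr_P^\Gamma N_P(b)$ lies in $J$, and modulo $\p$ it equals
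\[
[I:P]\Big(\sum_{g\in\Gamma_\p/I}gb\Big)^{|P|}\ne0 .
\]
Since $\bar Y$ is integral over $\bar Y^\Gamma$, it follows that $f^e=\sum c_i\tau_i$ for some $e$, with $c_i\in\bar Y^\Gamma$ and $\tau_i$ in the image of $J$.

Let $P'$ be a Sylow $p$-subgroup of $\Gamma$ and $q=|P'|$. Then $c_i^q$ is the image of $[\Gamma:P']^{-1}\tr_{P'}^\Gamma N_{P'}(\tilde c_i)$ for any lift $\tilde c_i$. As $J$ is an ideal, $f^{eq}=\sum c_i^q\tau_i^q$ lies in its image.
\end{proof}

For the rest of this section all spectra and smash products are $K(n)$-local. Let $G_0$ be a formal group of height $n$ over $\F_p$, and let $\F$ be a finite field over which all its endomorphisms are defined. Let $E$ be the associated Morava $E$-theory and $\m_E\subset E_0$ the maximal ideal. The group $\G=\Aut(G_0/\F)\rtimes\Gal(\F/\F_p)$ acts on $E$.

We recall some facts from \cite{DH04} and \cite[\S\S5,6]{Rog08}. For a closed subgroup $K\subset\G$ there is an $E_\infty$-ring $E^{hK}$ with $E_*E^{hK}=\Map(\G/K,E_*)$, the continuous functions. It is the colimit of the $E^{hKU}$ over the open normal subgroups $U$, and $E^{hU}$ is a faithful $\G/U$-Galois extension of the sphere. For a finite $\G$-set $X=\coprod\G/K_i$ put $S^X=\prod E^{hK_i}$. This spectrum is self-dual, and the dual of a restriction map is the transfer. On $E$-homology the transfer is summation over the fibres.

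\begin{definition}
Let $R$ be an $E_\infty$-ring with $K(n)_*R$ even, and put $\bar R=E_0R/\m_E$. We say that $R$ has \emph{finite inertia} if all inertia groups for the action of $\G$ on $\bar R$ are finite.
\end{definition}

Note that inertia groups lie in $\Aut(G_0/\F)$, because $\bar R$ is an $\F$-algebra.

\begin{thm}\label{split}
Suppose that $R$ has finite inertia, and let $H\subset\G$ be a finite subgroup.
\begin{enumerate}
\item Every $E_\infty$-map $\varphi:R\to E^{hH}$ which is onto in $K(n)$-homology has a section as a map of spectra.
\item If every finite $p$-subgroup of $\Aut(G_0/\F)$ is conjugate in $\G$ to a subgroup of $H$, then the unit of $R$ extends to a map $E^{hH}\to R$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose open normal torsion free pro-$p$ subgroups $U_1\supset U_2\supset\cdots$ of $\G$ which consist of strict automorphisms and have trivial intersection. For a finite $\G$-set $X$ put
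\[
M(X)=\pi_0(R\wedge S^X)=[S^X,R].
\]
This is a covariant functor by means of transfers.

\emph{Step 1.} Let $U$ be one of the $U_j$. It acts on $\bar R$ with trivial inertia, so $\bar R$ is a filtered union of finite Galois extensions of $\bar R^U$. Hence every $\bar R$-module with a compatible discrete $U$-action has no higher cohomology. This applies to the layers of the $\m_E$-adic filtration of $E_*R$. So the descent spectral sequence for $R\wedge E^{hU}$ collapses, and $\pi_0(R\wedge E^{hU})\to\bar R^U$ is onto.

\emph{Step 2.} Let $Z\to X$ be a map of finite $\G$-sets such that $Z^P\to X^P$ is onto for every finite $p$-subgroup $P$ of $\Aut(G_0/\F)$. We show that $M(Z)\to M(X)$ is onto.

We may assume $X=\G/K$. Choose $U=U_j\subset K$ acting trivially on $Z$. Apply Lemma \ref{transfer} to $\Gamma=K/U$, $Y=R\wedge E^{hU}$, $\bar Y=\bar R^U$ and $f=1$, with $\mathcal H$ the stabilizers of the points of $Z$ over the base point. The inertia groups of $\Gamma$ are the images of those of $K$ on $\bar R$, so the hypothesis of the lemma holds. We obtain a transfer in $M(X)$ which maps to $1$ in $\bar R$. Its Hurewicz image is an invariant function $\G/K\to E_0R$ which is invertible at the base point, hence everywhere. So this transfer is a unit. The image of the transfer is an ideal, and the assertion follows.

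\emph{Step 3.} Put $X_j=\G/HU_j$ for $j\ge1$, and let $X_0$ be a point. We show that the tower $M(X_j)$ satisfies the Mittag-Leffler condition.

Fix $j$. For each finite $p$-subgroup $P$ the images of $X_l^P$ in $X_j$ decrease with $l$ and so become constant. There are only finitely many conjugacy classes of such $P$, since a Sylow subgroup of $\G$ has finite rank \cite[Ch.~4]{DDMS99}. Hence one index $l=l(j)$ works for all of them. For $l'\ge l$ the projection $X_l\times_{X_j}X_{l'}\to X_l$ is then onto on $P$-fixed points for all $P$. By Step 2 it induces a surjection on $M$. Its composite with $X_l\to X_j$ factors through $X_{l'}$. So $M(X_l)$ and $M(X_{l'})$ have the same image in $M(X_j)$.

Consequently every element in the image of $M(X_{l(j)})\to M(X_j)$ belongs to a compatible sequence. In other words, the corresponding map $S^{X_j}\to R$ extends over $E^{hH}=\operatorname{colim}S^{X_i}$.

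\emph{Step 4.} In the situation of (2) every finite $p$-subgroup of $\Aut(G_0/\F)$ has a fixed point on $X_l$. By Step 2 the unit lies in the image of $M(X_l)\to M(X_0)$ for all $l$. Now Step 3 proves (2).

For (1) put $l=l(1)$. The map $\bar R\to\Map(\G/H,\F)$ is onto, and by Step 1 it remains onto on $U_l$-invariants. So there is $b\in\pi_0(R\wedge E^{hU_l})$ which maps to the characteristic function of $U_lH/H$. Consider $t=N_H(b)\in M(X_l)$. Modulo $\m_E$ the Hurewicz image of $\varphi(t)$ is an invariant function on $\G/H\times X_l$. Its restriction to the base point of $X_l$ is the characteristic function of $U_lH/H$. So it is the characteristic function of the graph of the projection $\G/H\to X_l$. This means that $\varphi t:S^{X_l}\to E^{hH}$ induces the standard inclusion $\Map(X_l,\F)\subset\Map(\G/H,\F)$.

By Step 3 the restriction of $t$ to $S^{X_1}$ extends to a map $\rho:E^{hH}\to R$. The composite $\varphi\rho$ induces a $U_1$-linear endomorphism of $\Map(\G/H,\F)$ which is the identity on $U_1$-invariants. A nonzero discrete $\F$-representation of a pro-$p$ group has nonzero invariants. So this endomorphism is injective. Since $U_1$ acts freely on $\G/H$, the module is injective, so the image has a complement. The complement has no invariants and therefore vanishes. Hence $\varphi\rho$ is an equivalence, and $\rho(\varphi\rho)^{-1}$ is a section.
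\end{proof}

\section{Example: String bordism at heights one and two}

In this section we apply Theorem \ref{split} to the string orientation. Throughout, $p$ is $2$ or $3$.

\begin{lemma}\label{inertia}
The ring $L_{K(n)}\MUs$ has finite inertia for all $n\geq1$.
\end{lemma}

\begin{proof}
Its $K(n)$-homology is even, and $\bar R$ represents the cubical structures on $G_0$. An element of an inertia group is an automorphism of $G_0$ which fixes a cubical structure $s$ over some field of characteristic $p$. It acts on $V(s)$ by a triangular matrix with diagonal entries in $\F^\times$. By Lemma \ref{weier}(1) it has finite order. So the inertia group meets a torsion free open subgroup of $\G$ trivially.
\end{proof}

\begin{thm}\label{K2}
The maps from $L_{K(2)}\MUs$ and $L_{K(2)}\MS$ to $L_{K(2)}\TMF$ have sections. Moreover, the characteristic number map
\[
L_{K(2)}\MS\lra L_{K(2)}(\TMF\wedge\BS_+)
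\]
has a retraction.
\end{thm}

\begin{proof}
Let $C$ be the supersingular curve $y^2+y=x^3$ for $p=2$ and $y^2=x^3-x$ for $p=3$. Take $G_0=\hat C$ and $\F=\F_{p^2}$. Then $L_{K(2)}\TMF=E^{hH}$ for $H=\Aut(C)\rtimes\Gal(\F/\F_p)$, see \cite[Ch.~12]{DFHH14}.

For $R=L_{K(2)}\MUs$ the map $\bar R\to\Map(\G/H,\F)$ is evaluation on the orbit of $\sigma$. By Lemma \ref{weier}(2) the stabilizer of $\sigma$ is $H$. So the image is an $\F$-subalgebra which separates points, and hence it is everything. Theorem \ref{split}(1) gives a section for $\MUs$, and composition with $\MUs\to\MS$ gives one for $\MS$.

A nontrivial finite $p$-subgroup of the quaternion division algebra over $\Q_p$ is isomorphic to $C_2$, $C_4$ or $Q_8$ for $p=2$, and to $C_3$ for $p=3$. By the Skolem--Noether theorem it is conjugate into $\Aut(C)$. Conjugation by the Frobenius endomorphism is the Galois action, so the conjugation can be realized in $\G$. Theorem \ref{split}(2) now gives a unital map $L_{K(2)}\TMF\to L_{K(2)}\MS$. Multiplication with it is a retraction of $L_{K(2)}\MS\to L_{K(2)}(\TMF\wedge\MS)$, and the Thom isomorphism finishes the proof.
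\end{proof}

Recall from \cite{Hop02} and \cite{DFHH14} that $\pi_*\TMF$ is periodic with periodicity class $\Delta^{24}$, and that $\pi_0\TMF$ maps onto $\Z[j]$ with nilpotent kernel. We fix a lift of $j$. It is invertible in $L_{K(1)}\TMF$.

\begin{prop}\label{K1}
Let $X$ be a finite $p$-torsion spectrum. Then $\pi_*L_{K(1)}(\TMF\wedge X)$ is generated over $\Z[j^{\pm1}]$ by the image of $\pi_*L_{K(1)}(\MS\wedge X)$.
\end{prop}

\begin{proof}
Apply Theorem \ref{split}(2) to $\MUs$ with $n=1$ and $H=\{\pm1\}$. We obtain a unital map $\rho:KO_p\to L_{K(1)}\MS$. It suffices to show that
\[
\bigvee_{i\in\Z}j^i\varphi\rho:\ \bigvee_{i\in\Z}KO_p\lra L_{K(1)}\TMF
\]
is a $K(1)$-local equivalence.

Both sides have even mod $p$ $K$-homology. On it the Adams operations act through the pro-$p$ group $\Lambda=\Z_p^\times/\pm1$. On the left we get a sum of copies of $\Map(\Lambda,\F_p)$, which is an injective discrete module. On the right we get the mod $p$ functions on ordinary elliptic curves with trivialized formal group \cite[Ch.~12]{DFHH14}, with invariants $\F_p[j^{\pm1}]$. The map is bijective on invariants. As in the last step of Theorem \ref{split}, it is therefore bijective.
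\end{proof}

\section{A Galois extension}

The results of the previous section concern completions. In order to return to bordism groups we need bounds on torsion, which we establish in this section. We keep $p\in\{2,3\}$ and localize everything at $p$.

For an $E_\infty$-ring $Y$ with $MU_*Y$ even let $\M_Y$ be the associated stack. It is affine over the stack of formal groups, and the Adams--Novikov spectral sequence of $Y$ begins with $H^*(\M_Y,\omega^*)$. Let $\D$ be the vector bundle on $\M_Y$ defined by the complex $D$ of Theorem \ref{known}. The following lemma is close to results of Hovey \cite{Hov97} and to \cite[\S4]{MNN17}.

\begin{lemma}\label{nilpotent}
Let $Y$ be an $E_\infty$-algebra over $\MUs$ with $MU_*Y$ even.
\begin{enumerate}
\item The map $Y\to MU\wedge Y$ is descendable. For every quasi-coherent sheaf $\mathcal F$ on $\M_Y$, the sheaf $\D\otimes\mathcal F$ has no higher cohomology.
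\item Every element of $H^0(\M_Y,\omega^i)$ has a power which comes from $\pi_*Y$.
\item For each $n\ge1$ there is $e_n\in\pi_*Y$ whose Hurewicz image is congruent to a positive power of $v_n$ modulo $(p,\dots,v_{n-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring of $\MUs$-module endomorphisms of $\MUs\wedge D$ has even homotopy, so its unit extends over $MU$. Hence $Y\wedge D$ is a retract of $MU\wedge Y\wedge D$ as a $Y$-module. Since $D$ has type zero, the thick subcategory theorem \cite{HS98} gives descendability. The retraction also shows that $\D\otimes\mathcal F$ is a summand of a sheaf pushed forward from an affine scheme along an affine map. This proves (1).

By (1) the spectral sequence has a horizontal vanishing line at a finite page. Its positive rows are torsion, so (2) follows from the Leibniz rule.

By (1) the endomorphism $v_n$ of $\D/(p,\dots,v_{n-1})$ lifts to a map $\D\to\D\otimes\omega^{p^n-1}$. Apply (2) to its determinant to obtain (3).
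\end{proof}

Fix a maximal ideal $\m$ of $\pi_0\TMF$ which contains $p$. Let $n=2$ if $\m$ is the supersingular point and $n=1$ otherwise.

\begin{definition}
Let $T=\TMF_\m$. Let $A$ be the localization of $\MS$ at all homogeneous elements which become invertible in $\pi_*T$.
\end{definition}

The map $\varphi$ extends to $A\to T$. An element of $\pi_*A$ is invertible if its image in $\pi_*T$ is. In particular the element $e_n\in\pi_*\MUs$ is invertible in $A$.

\begin{prop}\label{galois}
The ring $A$ is $L_n$-local. It has a faithful Galois extension $\tilde A$ with group $\Gamma=GL_2(\Z/N)$ which is even, weakly periodic and Landweber exact. The element $-1\in\Gamma$ acts trivially on $\pi_0\tilde A$ and by $[-1]$ on the formal group.
\end{prop}

\begin{proof}
Since $e_n$ is invertible, $(p,\dots,v_n)$ is the unit ideal of $MU_*A$. So smashing $MU\wedge A$ with $\TMF(N)$ is a faithfully flat base change. By Proposition \ref{flat} and the Thom isomorphism, $MU_*A$ is even and $\M_A$ is flat over the stack of formal groups. Moreover $\M_A$ is a localization of a closed substack of the stack of pairs $(G,s)$, and $\bar s=s$ holds on it.

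Lemma \ref{weier}(3) now defines a map $w$ from $\M_A$ to the stack of Weierstrass curves. It is affine. Indeed, a Weierstrass basis $x,y$ of $V(s)$ determines the coordinate $-x/y$. So the points of $\M_A$ with such a basis form a closed subscheme of the affine scheme of points with a basis and a coordinate.

By Lemma \ref{nilpotent}(2) a power of the discriminant of $C(s)$ comes from $\pi_*A$. Since $C(\sigma)=C$, its image in $\pi_*T$ is invertible. So it is invertible in $A$, and $w$ takes values in elliptic curves.

Let $\tilde\M\to\M_A$ be the $\Gamma$-torsor of level $N$ structures on $C(s)$. Since $w$ and the modular curve of level $N$ are affine, $\tilde\M$ is an affine scheme. The torsor gives compatible finite \'etale algebras over the homotopy rings of the terms of the cosimplicial ring $MU^{\wedge\bullet+1}\wedge A$. These lift uniquely to $E_\infty$-algebras \cite[\S7.5]{Lur17}. By Lemma \ref{nilpotent}(1) they descend to a faithful $\Gamma$-Galois extension $\tilde A$ of $A$, see \cite{Mat16}. Its stack is $\tilde\M$, so $\tilde A$ is even, weakly periodic and Landweber exact. As $(p,\dots,v_n)$ is the unit ideal, $\tilde A$ is $L_n$-local, and so is $A=\tilde A^{h\Gamma}$.

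Every point of $\M_A$ has the automorphism $[-1]$. By Lemma \ref{weier}(1) it induces an automorphism of order two on each geometric fibre of $C(s)$, and this can only be $-1$. The last assertion follows.
\end{proof}

Let an operator $v$ act on a module. We say that the $v$-torsion is \emph{bounded} if a single power of $v$ kills all elements which are killed by some power. This property passes to submodules and to extensions.

\begin{prop}\label{bounded}
Let $X$ be a finite spectrum.
\begin{enumerate}
\item The $p$-torsion in $A_*(X)$ is bounded.
\item Let $\m$ be supersingular, let $X$ be $p$-torsion and let $v$ be a $v_1$-self map of $X$. Then the $v$-torsion in $A_*(X)$ is bounded, and some power of $v$ maps $T_*(X)$ into $\m T_*(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $A$ is periodic, so it is enough to find bounds in each degree. By Landweber's filtration theorem, $\tilde A_*(X)$ has a finite filtration whose quotients are suspensions of modules $\tilde A_*/(p,\dots,v_{i-1})$ with $i\geq0$. So its $p$-torsion is bounded. The kernel of $A_*(X)\to\tilde A_*(X)$ is killed by $|\Gamma|$, and (1) follows.

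For (2) put $H=\{\pm1\}$ if $p=2$ and $H=1$ if $p=3$. Consider the invariant element $f=v_1^{12/(p-1)}/\Delta$ of $\pi_0\tilde A/p$. At a prime not containing $f$ the formal group has height one. The inertia group there is the automorphism group of a point of $\M_A$, and so it is a finite subgroup of $\Z_p^\times$. Hence its Sylow $p$-subgroup lies in $H$. Lemma \ref{transfer} gives a transfer $\tau\in\pi_0A$ from $A'=\tilde A^{hH}$ which is congruent to a positive power of $f$ modulo $p$. Note that $\varphi(\tau)\in\m$.

Both $\tau$ and $v$ are invertible on the $K(1)$-homology and nilpotent on the $K(2)$-homology of the $L_2$-local torsion ring $A\wedge\operatorname{End}(X)$. After passing to a power we may assume that $v$ is central \cite{HS98}. Inverting either element then gives the $K(1)$-localization, so each divides a power of the other. This proves the last assertion of (2) and reduces the first one to $\tau$-torsion. Multiplication by $\tau$ on $A$ factors through $A'$. So it suffices to bound the $\tau$-torsion in $A'_*(X)$.

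For $p=3$ we use the filtration above. Only $i\ge1$ occurs, and on each quotient $\tau$ is injective or zero.

For $p=2$ we use the spectral sequence $H^s(C_2;\tilde A_t(X))\Rightarrow A'_{t-s}(X)$. We treat the rows $s\ge3$ and $s\le2$ separately.

Let $\lambda$ be the sign representation. The elements of filtration at least $3$ are multiples of the Euler class $a\in\pi_0(\Sigma^{3\lambda}\tilde A)^{hC_2}$, which itself has filtration at least $3$. We claim that a power of $\tau$ kills $a$. The extension $A'\to\tilde A$ is faithful Galois, so homotopy fixed points commute with inverting $\tau$. Let us invert $\tau$. Then $v_1$ is invertible modulo $2$, and its class in $H^1(C_2;\pi_2\tilde A)=\pi_2\tilde A/2$ detects $\eta$.

The homotopy groups of $\tilde A$ and of $\Sigma^{3\lambda}\tilde A$ are invertible $\pi_0\tilde A$-modules, concentrated in one parity, on which $C_2$ acts by alternating signs. So in both spectral sequences $E_2=E_3$, and multiplication by $\eta$ is onto from row $0$ and bijective from positive rows. Since $\eta^4=0$ in the sphere, $\eta^4$ is a $d_3$-boundary for $\tilde A$. Dividing by $\eta$ gives a class $b$ with $d_3b=\eta^3$. A $d_3$-cycle for $\Sigma^{3\lambda}\tilde A$ in a row $s\ge3$ has the form $\eta^3b'$ with $d_3b'=0$, so it equals $d_3(bb')$. Hence these rows vanish at $E_4$, and $a=0$. This proves the claim. So a power of $\tau$ kills everything of filtration at least $3$ in $A'_*(X)$.

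For $s\le2$ we have $E_\infty^s\subset E_3^s$. It remains to bound the torsion in $E_3^s$. Put $E=\TMF(3)_{(2)}$ and $B=\pi_0(\tilde A\wedge E)$, and let $C_2$ act diagonally on $\tilde A\wedge E$. The ring $B$ is faithfully flat over $\pi_0\tilde A$ and flat over $E_0$. It classifies isomorphisms between the two formal groups. These commute with $[-1]$, so $C_2$ acts trivially on $B$. By evenness all elements of $B$ are $d_2$-cycles. Writing $E_3(-)$ for the third page of the homotopy fixed point spectral sequence, we obtain
\[
E_3(\tilde A\wedge X)\subset B\otimes_{\pi_0\tilde A}E_3(\tilde A\wedge X)\cong E_3(\tilde A\wedge E\wedge X)\cong B\otimes_{E_0}E_3(E\wedge X).
\]
In each bidegree $E_3(E\wedge X)$ is a finitely generated module over the noetherian ring $E_0$, and it is killed by a power of $2$. So its torsion with respect to the Hasse invariant is bounded, and this persists after the flat base change to $B$. In $B/2$ the element $\tau$ is a unit times a power of the Hasse invariant. This gives the required bound.
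\end{proof}

\section{Geometric cycles}

We can now remove the completions. For a finite spectrum $X$, each group $\TMF_i(X)$ is a finitely generated module over the noetherian ring $\pi_0\TMF$, see \cite{MM15}. In the situation of Section 5 let us call $X$ \emph{good} if the image of $A_*(X)$ generates $T_*(X)$ as a $T_*$-module.

\begin{lemma}\label{descent}
Let $v$ be a self map of a finite spectrum $X$. Suppose that the $v$-torsion in $A_*(X)$ is bounded and that a power of $v$ maps $T_*(X)$ into $\m T_*(X)$. If the cofibres $X/v^k$ are good for all $k\geq1$, then $X$ is good.
\end{lemma}

\begin{proof}
Let $v^b$ kill the $v$-torsion, and choose $k$ with $v^kT_*(X)\subset\m T_*(X)$. Let $x\in T_*(X)$. Write its image in $T_*(X/v^{k+b})$ as $\sum t_i\varphi(y_i)$ with $y_i\in A_*(X/v^{k+b})$. The boundaries of the $y_i$ in $A_*(X)$ are $v$-torsion, and the map $X/v^{k+b}\to X/v^k$ multiplies boundaries by $v^b$. So the images of the $y_i$ in $A_*(X/v^k)$ come from elements $y_i'\in A_*(X)$. Then $x-\sum t_i\varphi(y_i')$ is divisible by $v^k$, and Nakayama's lemma applies.
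\end{proof}

\begin{thm}\label{main}
For every spectrum $X$ the map
\[
\MS_*(X)\otimes_{\MS_*}\TMF_*\lra\TMF_*(X)
\]
is onto.
\end{thm}

\begin{proof}
We may assume that $X$ is finite, and we may localize at a maximal ideal $\m$ of $\pi_0\TMF$. It contains a prime $p$.

If $p\ge5$, then $\MUs_{(p)}$ is even by Theorem \ref{known}(3), so it receives a ring map from $MU$. Since $\TMF_{(p)}$ is Landweber exact, the image of $MU_*(X)$ already generates.

Let $p\in\{2,3\}$. The ring $A$ is obtained from $\MS$ by inverting elements which are units in $T$. So we have to show that every finite spectrum is good. By Proposition \ref{bounded}(1) and Lemma \ref{descent} with $v=p$, it suffices to consider $p$-torsion spectra $X$.

Suppose that $\m$ is ordinary. Then $A\wedge X$ is $K(1)$-local by Proposition \ref{galois}, so it receives a map from $L_{K(1)}(\MS\wedge X)$. The spectrum $T\wedge X$ is a localization of $\TMF[j^{-1}]\wedge X=L_{K(1)}(\TMF\wedge X)$. Hence $X$ is good by Proposition \ref{K1}.

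Suppose that $\m$ is supersingular. Choose a $v_1$-self map of $X$. By Proposition \ref{bounded}(2) and Lemma \ref{descent}, it suffices to consider spectra $X$ of type at least $2$. For these $A\wedge X$ is $K(2)$-local and $T\wedge X=L_{K(2)}(\TMF\wedge X)$. We obtain a factorization
\[
L_{K(2)}(\MS\wedge X)\lra A\wedge X\lra T\wedge X
\]
of a map which has a section by Theorem \ref{K2}. So $X$ is good.
\end{proof}

By Theorem \ref{known}(4) there is a closed string manifold $W$ of dimension $576$ with $\varphi[W]=\Delta^{24}$.

\begin{cor}\label{cycles}
The map $\MS_*(X)[W^{-1}]\to\TMF_*(X)$ is onto for every spectrum $X$. In particular, for every space $X$ and every $x\in\TMF_i(X)$ there are an integer $k\geq0$, a closed string manifold $M$ of dimension $i+576k$ and a map $f:M\to X$ with
\[
f_*[M]_{\TMF}=\Delta^{24k}x .
\]
\end{cor}

\begin{proof}
Every element of $\TMF_*$ lies in the image of $\varphi$ after multiplication by a power of $\Delta^{24}$. Now use Theorem \ref{main}.
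\end{proof}

\begin{example}
Apply the corollary to the smash product of $X_+$ with a Moore spectrum. It shows that, up to periodicity, every class in $\TMF_*(X;\Z/k)$ is represented by a string $\Z/k$-manifold in the sense of Sullivan.
\end{example}

\begin{example}
Let $P_1,P_2,\ldots$ be closed string manifolds with $\varphi[P_i]=0$. Then $\varphi$ extends to the bordism theory of string manifolds with these singularities, formed as in \cite{Baa73} or \cite{BL13}. As far as $\TMF$ can see, all such singularities can be resolved: the product of a singular cycle in $X$ with a sufficiently high power of $W$ has the same class in $\TMF_*(X)$ as a smooth one.
\end{example}

Finally we show that Theorem \ref{main} cannot be improved to an isomorphism.

\begin{prop}
Let $p=3$. The map \eqref{CF} is not injective for the complex $D$ of Theorem \ref{known}.
\end{prop}

\begin{proof}
Let $\m$ be the supersingular point. The map $A_*\to T_*$ is onto by Theorem \ref{known}(4). Let $I$ be its kernel. If \eqref{CF} is injective for $D$, then the kernel of $A_*(D)\to T_*(D)$ is $I\cdot A_*(D)$.

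By Theorem \ref{main} for $X=MU$, the stack $\M_T$ is closed in $\M_A$. Let $\mathcal J$ be its ideal sheaf. By Lemma \ref{nilpotent}(1) the functor $H^0(\M_A,\D\otimes-)$ is exact, and the kernel above is $H^0(\M_A,\D\otimes\mathcal J\otimes\omega^*)$.

Let $C$ and $H$ be as in the proof of Theorem \ref{K2}, and let $P\subset H$ be the normal subgroup of order $3$. Write $\D_0$ and $J_0$ for the fibres of $\D$ and $\mathcal J$ at $C$. By exactness the kernel maps onto $(\D_0\otimes J_0\otimes\omega^*)^H$. On the other hand $I$ maps into $J_0^P\otimes\omega^*$. Using exactness once more, we get
\[
(\D_0\otimes J_0/J_0^P\otimes\omega^*)^H=0 .
\]
A nonzero representation of $P$ in characteristic $3$ has nonzero invariants, and $\Aut(C)/P\cong\Z/4$ acts faithfully on $\omega$. It follows that $P$ acts trivially on $J_0$.

The fibre of $\M_T$ over the formal group $\hat C$ is the profinite orbit of $\sigma$. So by Proposition \ref{flat}, $J_0$ is the cotangent space at $\sigma$ of the scheme of cubical structures $s$ on $\hat C$ with $\bar s=s$. An even function $\ell$ on $\hat C$ with $\ell(0)=0$ defines the tangent vector $\sigma\cdot\delta^2(1+\varepsilon\ell)$. This assignment is equivariant. It is injective, because a formal group of finite height has no nonzero homomorphism to the additive group. But the generator $x\mapsto x+1$ of $P$ moves the even function $1/x$. This is a contradiction.
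\end{proof}

\end{document}
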